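\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathsf P}
\newcommand{\EE}{\mathsf E}
\newcommand{\Hf}{\mathcal H}
\newcommand{\Df}{\mathcal D}
\newcommand{\Bf}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Exact Lifshitz tail for attractive Poisson potentials]{Exact Lifshitz tail and one-island localization for attractive Poisson potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The operator $-\Delta-V$ in $\R^d$ is studied, where $V$ is the Poisson shot noise generated by an arbitrary compactly supported $C^3$ function that is positive somewhere. We obtain (a) the asymptotics of the integrated density of states at $-\infty$ up to a factor $1+o(1)$; (b) a Poisson limit theorem for the extreme eigenvalues in large domains; (c) localization of the parabolic Anderson model in a single shrinking ball, and a limit law for its total mass.
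\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find the exact asymptotic density of deep bound states of a quantum particle among attractive Poisson impurities, and to use it to describe the edge of the spectrum and the associated heat equation. Let us first fix the model and explain the idea of the argument.

Let $\omega$ be a Poisson point process in $\R^d$, $d\ge1$, with intensity $\rho>0$, and let
\[
V(x)=\int u(y-x)\,\omega(dy).
\]
Our only assumption on the real function $u$ is
\begin{equation}\label{ass}
u\in C^3(\R^d),\qquad \operatorname{supp}u\text{ is compact},\qquad u_*:=\max u>0 .
\end{equation}
Denote by $N(E)$ the number of states of $-\Delta-V$ below $-E$ per unit volume, that is, the \emph{integrated density of states} at $-E$. The classical result on its tail, due to Pastur (\cite{Pa77}, \cite[\S9]{PF92}), is
\begin{equation}\label{pastur}
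\ln N(E)\sim-\frac{E\ln E}{u_*},\qquad E\to+\infty .
\end{equation}
A finer approximation is suggested by the \emph{optimal fluctuation method} of the physics literature (\cite{Li64}, \cite{HL66}, \cite{ZL66}). For a density of impurities $m\ge0$ put
\[
V_m(x)=\int u(y-x)m(y)\,dy,\qquad \Hf(m|m')=\int\Big(m\ln\frac m{m'}-m+m'\Big)dy,
\]
and let
\begin{equation}\label{I}
I(E)=\inf\big\{\Hf(m|\rho):\ \sup\operatorname{spec}(\Delta+V_m)\ge E\big\}
\end{equation}
be the least entropy cost of a state of depth $E$. The problem is whether $N(E)$ equals $e^{-I(E)}$ up to a computable prefactor. We prove that it does:
\begin{equation}\label{main0}
N(E)\sim\frac{\sqrt{\det J}}{(2\pi)^{(d+1)/2}\,\theta\sqrt{u_*E}}\;e^{-I(E)},
\end{equation}
where the number $\theta=\theta(E)$ and the matrix $J=J(E)$ are given by
\begin{equation}\label{thetaJ}
\rho\int ue^{\theta u}\,dy=E,\qquad J=\rho\,\theta^2\int\nabla u\,\nabla u^{\top}e^{\theta u}\,dy .
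\end{equation}

The top eigenvalue of $\Delta+V$ is the supremum of $\int V\phi^2-\int|\nabla\phi|^2$ over normalized $\phi$. For a single $\phi$ this is an infinitely divisible variable, whose tail is accessible by the saddle point method. Halperin and Lax \cite{HL66} proposed, for Gaussian potentials, to keep only the translates of one well chosen $\phi$. We show that in our model this loses a factor $1+o(1)$ only. The point is that the error made in the eigenvalue is always much smaller than the entropy cost of the fluctuation which causes it. This holds without any condition on the shape of $u$, because the typical deep well has a non-degenerate extremum even when $u$ does not. The translations then produce the factor $\sqrt{\det J}$ in \eqref{main0}.

The proof also gives the ratio $N(E+s/\theta)/N(E)\to e^{-s}$, which cannot be read off from \eqref{pastur}. This ratio is the key to two further questions. One concerns the fluctuations of the extreme eigenvalues in a large domain. The other concerns the \emph{parabolic Anderson model}
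\begin{equation}\label{pam}
\partial_tv=\Delta v+Vv,\qquad v(0,\cdot)=\delta_0,
\end{equation}
where one asks how many islands carry the total mass $U(t)=\int v(t,x)\,dx$.

Logarithmic asymptotics of $N$ were extended to singular wells by Klopp and Pastur \cite{KP99}; see Nakagawa \cite{Na26} for Gibbs point processes and recent references. Precise asymptotics are known for some solvable one-dimensional models \cite{PF92} and for lattice operators with independent potentials \cite{Kl00}. For \eqref{pam}, the leading term of $\ln U(t)$ was found by Carmona and Molchanov \cite{CM95}. For $u$ with a parabolic maximum, second terms were found by G\"artner and K\"onig \cite{GK00} for the moments, and by G\"artner, K\"onig and Molchanov \cite{GKM00} almost surely. Eigenvalue order statistics and one-island localization are known on $\mathbb Z^d$ for various independent potentials, see \cite{As16}, \cite{KLMS09}, \cite{BK16}, \cite{BKS18}. The top of the spectrum for correlated Gaussian fields on $\mathbb Z^d$ was described by Cannizzaro, Labb\'e and van Zuijlen \cite{CLZ25}, who also linearize the eigenvalue around a deterministic profile. For one-dimensional white noise see \cite{Mc94}, \cite{DL20}, \cite{KKY26}. To our knowledge, neither an asymptotic equivalent of $N$, nor a limit law for the extreme eigenvalues, nor one-island localization was known for any $u$ satisfying \eqref{ass}, in any dimension.

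The paper is organized as follows. Formula \eqref{main0} is proved in Section \ref{s2}. In Section \ref{s3} we show that the extreme eigenvalues in a domain $LD$, $L\to\infty$, together with their localization centres, converge to a Poisson process. In particular, the ground state energy has Gumbel fluctuations of order $1/\ln\ln L$. In Section \ref{s4} we prove that almost all the mass of $v(t,\cdot)$ lies in one ball of radius $(\ln t)^{-\kappa}$, for any $\kappa<1/4$, at a distance of order $t/\sqrt{\ln t\,\ln\ln t}$ from the origin. We also find the joint limit law of its centre and of $\ln U(t)$. Section \ref{s5} contains explicit expressions for the exponent and the prefactor. Singular, discontinuous and long-range $u$ are not treated here.

\section{The main result}\label{s2}

\subsection{Preliminaries}
We write $B(x,r)$ for an open ball and $B_r=B(0,r)$, and fix $R$ with $\operatorname{supp}u\subset B_R$. Positive constants $c,C$ do not depend on $E$ and may change from line to line. All estimates are meant for large $E$.

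For an open set $D$ in $\R^d$ or in a torus, let $\lambda_1(D,W)\ge\lambda_2(D,W)\ge\dots$ be the Dirichlet eigenvalues of $\Delta+W$. For unbounded $D$, $\lambda_1$ is the top of the spectrum. We omit $W$ when $W=V$, and put $n(D,E)=\#\{k:\lambda_k(D)>E\}$. By superadditivity,
\begin{equation}\label{super}
N(E)=\lim_{|Q|\to\infty}\frac{\EE\, n(Q,E)}{|Q|}=\sup_Q\frac{\EE\, n(Q,E)}{|Q|},
\end{equation}
where $Q$ runs over cubes.

We use the IMS formula \cite[Ch.~3]{CFKS87}: if the $\chi_j$ are Lipschitz and $\sum\chi_j^2=1$, then
\[
\int|\nabla f|^2=\sum_j\int|\nabla(\chi_jf)|^2-\int f^2\sum_j|\nabla\chi_j|^2 .
\]
Suppose the space is tiled by cubes of side $k\ge2E$, and let $Q_j^+$ be the concentric cubes of side $k+2E$. One can take $\chi_j$ supported in $Q_j^+$ with $\sum|\nabla\chi_j|^2\le CE^{-2}$. By the min-max principle, for any potential and any $E'$,
\begin{equation}\label{ims}
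\begin{aligned}
n(D,E')&\le\sum_jn(D\cap Q_j^+,E'-1/E),\\
\lambda_1(D)&<\sup_j\lambda_1(D\cap Q_j^+)+1/E .
\end{aligned}
\end{equation}

The first equation in \eqref{thetaJ} has a unique solution, which increases with $E$. Put
\[
m_0=\rho e^{\theta u},\qquad V_0=V_{m_0},\qquad E_s=E+s/\theta .
\]
The normalized restriction of $m_0$ to $B_R$ concentrates where $u$ is close to $u_*$. Hence
\begin{equation}\label{basic}
\theta\sim\frac{\ln E}{u_*},\qquad\int_{B_R}m_0\sim\frac E{u_*},\qquad\int u^2m_0\sim u_*E,\qquad\|V_0\|_{C^3}\le CE .
\end{equation}
In particular, the factors $\theta^C$ below are smaller than any positive power of $E$.

\begin{lem}\label{l1}
One has $V_0(0)=E$, $\nabla^2V_0(0)=-J/\theta$, and
\[
E-V_0(x)\ge c\,\theta^{-1}E\min(|x|^2,1).
\]
Consequently, the eigenvalues of $J$ lie between $cE$ and $C\theta E$.
\end{lem}

\begin{proof}
The two identities follow from \eqref{thetaJ} and an integration by parts. Let $g=\sqrt{m_0}-\sqrt\rho$. This function is supported in $B_R$, and $\|g\|_2^2\ge cE$. The elementary inequality
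\begin{equation}\label{hell}
a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2
\end{equation}
gives
\[
\theta\,(E-V_0(x))=\Hf\big(m_0|m_0(\cdot-x)\big)\ge\|g-g(\cdot-x)\|_2^2 .
\]
For $k=\lceil2R/|x|\rceil$ the functions $g$ and $g(\cdot-kx)$ have disjoint supports, so $\sqrt2\,\|g\|_2\le k\|g-g(\cdot-x)\|_2$. This proves the estimate. The bounds for $J$ follow from it and from \eqref{basic}.
\end{proof}

It is convenient to work on the torus $\TT=\R^d/\ell\mathbb Z^d$ with $\ell=\lceil E\rceil^3$. The functions $m_0$ and $V_0$ are constant outside $B_{2R}$, and we regard them as functions on $\TT$. Let $\mu=\lambda_1(\TT,V_0)$, let $\phi>0$ be the normalized eigenfunction, and put
\[
T=\int|\nabla\phi|^2,\qquad\sigma(x)=E^{-1/2}+\min(|x|^2,1),
\]
\[
q(f)=\int\big(|\nabla f|^2+(\mu-V_0)f^2\big).
\]

\begin{lem}\label{l2}
{\rm(i)} $\mu=E-\tr\sqrt{J/(2\theta)}+O(E^{2/5})$. Moreover, $T\le CE^{1/2}$ and $\int\sigma\phi^2\le\theta^CE^{-1/2}$.

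{\rm(ii)} If $f\perp\phi$, then $q(f)\ge\theta^{-C}E\int\sigma f^2$.

{\rm(iii)} $\int\phi^2\,\nabla V_0=0$, and $\big|\int g\phi^2-g(0)\big|\le\theta^CE^{-1/2}\|g\|_{C^2}$ for all $g\in C^2(\TT)$.
\end{lem}

\begin{proof}
We compare $-\Delta+E-V_0$ with the oscillator $-\Delta+\langle Jx,x\rangle/(2\theta)$ in $\R^d$. The two lowest eigenvalues of the oscillator satisfy
\[
e_1=\tr\sqrt{J/(2\theta)},\qquad e_2-e_1\ge c\sqrt{E/\theta},\qquad e_2\le CE^{1/2}.
\]
Let $r=E^{-1/5}$. On $B_{2r}$ the two potentials differ by $O(Er^3)=O(E^{2/5})$. Outside $B_r$ both exceed $cE^{3/5}/\theta$, which is much larger than $e_2$. Apply the IMS formula with one cutoff supported in $B_{2r}$ and one vanishing on $B_r$. It shows, first for the oscillator and then for the other operator, that the two lowest eigenvalues are within $O(r^{-2})=O(E^{2/5})$ of those of the Dirichlet restriction to $B_{2r}$. Hence
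\[
\lambda_k(\TT,V_0)=E-e_k+O(E^{2/5}),\qquad k=1,2 .
\]
Now (i) follows from $T+\int(E-V_0)\phi^2=E-\mu$ and Lemma \ref{l1}.

For $f\perp\phi$ we get $q(f)\ge c\sqrt{E/\theta}\,\|f\|_2^2$. Also, by Lemma \ref{l1},
\[
q(f)\ge c\theta^{-1}E\int\min(|x|^2,1)f^2-CE^{1/2}\|f\|_2^2 .
\]
These two bounds give (ii).

The function $a\mapsto\int V_0(a+x)\phi^2(x)\,dx-T$ does not exceed $\mu$ and equals $\mu$ at $a=0$. So $\int\phi^2\,\nabla V_0=0$. Since $\nabla V_0(x)=-\theta^{-1}Jx\,1_{|x|\le1}+O(E\sigma(x))$, this yields $|\int_{B_1}x\phi^2|\le\theta^CE^{-1/2}$. It remains to integrate the expansion
\[
g(x)=g(0)+\nabla g(0)\cdot x\,1_{|x|\le1}+O(\sigma(x)\|g\|_{C^2}).\qedhere
\]
\end{proof}

The next lemma controls the error of the Halperin--Lax approximation. For $W\in C^2(\TT)$ and $r\ge0$ put
\[
S_W(a)=\int W(a+x)\phi^2(x)\,dx,\qquad\Xi(r)=\min(r^2/E,\,r).
\]

\begin{lem}\label{l3}
Let $S_W$ attain its maximum at $a$, and let $\delta=\|W(a+\cdot)-V_0\|_{C^2}$. Then
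\[
0\le\lambda_1(\TT,W)-S_W(a)+T\le E^{-1/20}\,\Xi(\delta).
\]
If $\delta\le E^{4/5}$, then also $\lambda_2(\TT,W)\le S_W(a)-T-E^{1/3}$.
\end{lem}

\begin{proof}
We may assume $a=0$. The lower bound is the variational principle. By Lemma \ref{l2}(iii),
\[
\lambda_1(\TT,W)\le\max W\le S_W(0)+\theta^CE^{-1/2}(E+\delta),
\]
which is sufficient when $\delta>E^{4/5}$.

Let $\delta\le E^{4/5}$, $G=W-V_0$ and $\bar G=\int G\phi^2$, so that $\mu+\bar G=S_W(0)-T$. Since $\int\phi^2\,\nabla G=\nabla S_W(0)=0$, we have
\[
|\nabla G(0)|\le C\delta\int\min(|x|,1)\phi^2\le\theta^C\delta E^{-1/4}.
\]
Therefore $|G-G(0)|\le\theta^C\delta\sigma$, and so $|G-\bar G|\le\theta^C\delta\sigma$. Take a normalized $\psi=\alpha\phi+f$ with $f\perp\phi$. By the Cauchy inequality and Lemma \ref{l2}(i),(ii),
\begin{align*}
\int\big(W\psi^2-|\nabla\psi|^2\big)-\mu-\bar G&=-q(f)+\int(G-\bar G)(2\alpha\phi f+f^2)\\
&\le-\tfrac12q(f)+|\alpha|\,\theta^C\delta E^{-3/4}\sqrt{q(f)} .
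\end{align*}
The right hand side never exceeds $\theta^C\delta^2E^{-3/2}$, which proves the bound for $\lambda_1$. For $\alpha=0$ it is at most $-\theta^{-C}E^{1/2}$, which proves the bound for $\lambda_2$.
\end{proof}

\subsection{Formulation and discussion}

\begin{theorem}\label{t1}
Assume \eqref{ass}, and let $I$, $\theta$, $J$ be defined by \eqref{I} and \eqref{thetaJ}. Then for every $s\in\R$
\begin{equation}\label{main}
N\Big(E+\frac s{\theta(E)}\Big)\sim\frac{\sqrt{\det J(E)}}{(2\pi)^{(d+1)/2}\,\theta(E)\sqrt{u_*E}}\;e^{-I(E)-s},\qquad E\to+\infty .
\end{equation}
\end{theorem}

\begin{rem}\textit{(On the assumption).}
The function $u$ may change sign. Its maximum may be degenerate, attained at several points, or attained on a set with interior.
\end{rem}

\begin{rem}\textit{(On the prefactor).}
The factor $(\theta\sqrt{2\pi u_*E})^{-1}$ is the usual saddle point prefactor for the tail of one Poisson integral. The matrix $J$ is the Fisher information about the location of a Poisson cloud with intensity $m_0$. Thus the remaining factor $\sqrt{\det(J/2\pi)}$ counts the distinguishable positions of the well per unit volume.
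\end{rem}

\subsection{Proof}
In Steps 1--4 the process $\omega$ lives on $\TT$. We write $S=S_V$ and $n=n(\TT,E_s)$ with $s$ fixed, and evaluate $\EE\,n$. Step 5 identifies the exponent, and Step 6 returns to $\R^d$.

\smallskip
\textit{Step 1: changing the measure.}
We have
\[
S(a)=\int w(y-a)\,\omega(dy),\qquad w(y)=\int u(y-x)\phi^2(x)\,dx .
\]
Clearly $\int(|w|+|\nabla w|)\le C$, and $\|w-u\|_{C^1}\le\theta^CE^{-1/2}$ by Lemma \ref{l2}(iii). Hence the function $\theta'\mapsto\rho\int we^{\theta'w}$ equals $E+O(\theta^CE^{1/2})$ at $\theta'=\theta$, and its derivative lies between $cE$ and $CE$ for $|\theta'-\theta|\le1$. So the saddle point equation
\[
\rho\int we^{\tilde\theta w}=E+T
\]
has a solution $\tilde\theta=\theta+O(\theta^CE^{-1/2})$. The function $\tilde m=\rho e^{\tilde\theta w}$ equals $m_0(1+O(\theta^CE^{-1/2}))$ uniformly on $\TT$. Therefore
\begin{equation}\label{mom}
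\begin{gathered}
\|V_{\tilde m}-V_0\|_{C^2}\le\theta^CE^{1/2},\qquad K:=\int w^2\tilde m\sim u_*E,\\
\theta^2\int\nabla w\,\nabla w^\top\tilde m=J+O(\theta^CE^{1/2}).
\end{gathered}
\end{equation}
Also $\int\tilde m\,\nabla w=\int\tilde m\,w\nabla w=0$, because the integrands are gradients.

Let $\tilde\PP$ be the law of the Poisson process with intensity $\tilde m$, and put
\begin{gather*}
\eta=\tilde\theta\,(S(0)-E-T),\qquad\zeta=\theta J^{-1/2}\nabla S(0),\\
\Df=\tilde\theta(E+T)-\int(\tilde m-\rho).
\end{gather*}
Then $d\PP/d\tilde\PP=e^{-\Df-\eta}$ and $\Df\sim\theta E$.

Let $a^*$ be a maximum point of $S$, chosen so that the $\PP$-law of $(\omega,a^*)$ is shift invariant. (Apply any measurable selection rule after an independent uniform shift.) Let $\Bf=J^{-1/2}B_1$. For every shift invariant functional $\Phi(\omega)\ge0$ we have $\EE[\Phi;\,a^*\in\Bf]=|\Bf|\,\ell^{-d}\,\EE\Phi$. That is,
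\begin{equation}\label{tilt}
\ell^{-d}\,\EE\Phi=\frac{\sqrt{\det J}}{|B_1|}\,e^{-\Df}\;\tilde\EE\big[\Phi e^{-\eta};\ a^*\in\Bf\big].
\end{equation}
We shall use this with $\Phi=n$.

Note that $|a|\le CE^{-1/2}$ for $a\in\Bf$. Suppose that $S_W$ is maximal at some $a\in\Bf$, and let $r=\|W-V_{\tilde m}\|_{C^2}$. Then $\delta\le r+\theta^CE^{1/2}$ in Lemma \ref{l3}, and hence
\begin{equation}\label{lin}
0\le\tilde\theta\,\big(\lambda_1(\TT,W)-S_W(a)+T\big)\le E^{-1/25}\big(1+\Xi(r)\big).
\end{equation}

\smallskip
\textit{Step 2: large fluctuations are negligible.}
Let $F=\|V-V_{\tilde m}\|_{C^2}$ and $r_0=\theta^2E^{1/2}$. We claim that
\begin{equation}\label{conc}
\tilde\PP(F>r)\le e^{-c\,\Xi(r)},\qquad r\ge r_0 .
\end{equation}
Take a $1/E$-net in $\TT$ with at most $E^C$ points. At a point $x$ of the net, consider the derivatives of $V$ of order at most $2$ and the number $\omega(B(x,R+1))$. These are Poisson integrals of bounded functions, with variances at most $CE$. By Bernstein's inequality, all of them are within $cr$ of their means, except on an event of probability at most $E^Ce^{-c\Xi(r)}$. Outside this event $\|V-V_{\tilde m}\|_{C^3}\le C(E+r)$, and so $F\le r$. The factor $E^C$ is absorbed since $\Xi(r)\ge\theta^4$. This proves \eqref{conc}.

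If $a^*\in\Bf$, then
\[
S(a^*)-S(0)\le C(E+F)|a^*|^2\le C(1+F/E),
\]
because $\nabla S(a^*)=0$. If in addition $n\ge1$, then \eqref{lin} gives
\[
-\eta\le E^{-1/25}(1+\Xi(F))+C\theta(1+F/E)+2|s| .
\]
Counting the eigenvalues of the Laplacian on $\TT$, we also get $n\le C\ell^d(E+F)^{d/2}$. Thus $ne^{-\eta}\le e^{o(\Xi(F))}$ uniformly on $\{a^*\in\Bf,\ F>r_0\}$. Summing \eqref{conc} over dyadic values of $r$, we obtain
\begin{equation}\label{tail}
\tilde\EE\big[ne^{-\eta};\ a^*\in\Bf,\ F>r_0\big]\le e^{-c\theta^4},
\end{equation}
which is smaller than any power of $E$.

\smallskip
\textit{Step 3: the local limit theorem.}
Let $\gamma_d$ be the standard Gaussian measure. We show that
\begin{equation}\label{llt}
\theta\sqrt{2\pi K}\;\tilde\PP(\eta\in dx,\ \zeta\in dz)\to dx\,\gamma_d(dz)\quad\text{vaguely},
\end{equation}
and that $\tilde\PP(\eta\in[x,x+1])\le C/(\theta\sqrt K)$ uniformly in $x$. For $\tau\in\R$ and a fixed $\xi\in\R^d$,
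\[
\varphi(\tau,\xi):=\tilde\EE\,e^{i\tau\eta/\tilde\theta+i\xi\cdot\zeta}=\exp\int(e^{ig}-1-ig)\,\tilde m,
\]
where $g=\tau w-\theta\,\xi\cdot J^{-1/2}\nabla w$. If $\tau=v/\sqrt K$ with $v$ fixed, then $\|g\|_\infty\to0$ and $\int g^2\tilde m\to v^2+|\xi|^2$ by Step 1. Hence $\varphi\to e^{-(v^2+|\xi|^2)/2}$. The inequality $1-\cos\alpha\le2(1-\cos(\alpha+\beta))+\beta^2$ gives
\[
|\varphi(\tau,\xi)|\le C_\xi\,e^{-A(\tau)/2},\qquad A(\tau)=\int(1-\cos\tau w)\,\tilde m .
\]
For $|\tau|\le\tau_0:=1/\|u\|_\infty$ we have $A(\tau)\ge cK\tau^2$.

For larger $\tau$ we use the regularity of the kernel in place of a Cram\'er condition, as Knopova and Kulik \cite{KK11} do for L\'evy driven integrals. Let $\tau_0\le|\tau|\le M\theta$ with $M$ fixed. The function $w$ takes all values in $[\max w-1/\theta,\max w]$. So there is a point $y_0$ with $w(y_0)$ in this interval and
\[
\operatorname{dist}(\tau w(y_0),2\pi\mathbb Z)\ge\tau_0/(2\theta).
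\]
On $B(y_0,\theta^{-3})$ we then have $1-\cos\tau w\ge c\theta^{-2}$ and $\tilde m\ge c\max\tilde m\ge cE$. Thus $A(\tau)\ge\theta^{-C}E$.

We conclude by the standard smoothing argument \cite[Ch.~10]{Br68}. Let $h$ be continuous and integrable, with compactly supported Fourier transform $\hat h$. By the above bounds,
\begin{align*}
\tilde\theta\sqrt{2\pi K}\;\tilde\EE\big[h(\eta)e^{i\xi\cdot\zeta}\big]&=\sqrt{\frac K{2\pi}}\int\hat h(\tau/\tilde\theta)\,\varphi(\tau,\xi)\,d\tau\\
&\to e^{-|\xi|^2/2}\int h .
\end{align*}
Fix one strictly positive $h$ of this kind. Applying this relation to $h(x)e^{ivx}$, $v\in\R$, and using L\'evy's continuity theorem, we get \eqref{llt}. Applying the identity to the translates of $h$, we get the uniform bound.

\smallskip
\textit{Step 4: the main contribution.}
Let $F\le r_0$. Then
\[
\|S-V_0\|_{C^2}\le\|V-V_0\|_{C^2}+CE\int\min(|x|,1)\phi^2\le E^{4/5}.
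\]
By Lemma \ref{l1}, $|a^*|\le\theta E^{-1/10}$. On the segment from $0$ to $a^*$ we thus have $\nabla^2S=-J/\theta+O(\theta E^{9/10})$. Put $\zeta^*=J^{1/2}a^*$. Taylor's formula at $a^*$ gives
\[
|\zeta-\zeta^*|=o(1)|\zeta^*|,\qquad\theta\,(S(a^*)-S(0))=\big(\tfrac12+o(1)\big)|\zeta^*|^2,
\]
with non-random bounds for the $o(1)$ terms. The event $a^*\in\Bf$ means $|\zeta^*|<1$. On this event, by \eqref{lin},
\[
\tilde\theta\,(\lambda_1(\TT)-E)=\eta+|\zeta|^2/2+o(1).
\]
On the same event, $n\ge2$ implies $\eta\ge E^{1/3}$ by Lemma \ref{l3}. Hence
\begin{equation}\label{two}
\tilde\EE\big[ne^{-\eta};\ a^*\in\Bf,\ F\le r_0,\ n\ge2\big]\le E^Ce^{-E^{1/3}} .
\end{equation}
Fix $\eps>0$. By \eqref{conc}, \eqref{tail} and \eqref{two}, up to errors smaller than any power of $E$, the expectation $\tilde\EE[ne^{-\eta};\,a^*\in\Bf]$ lies between the two numbers
\[
\tilde\EE\big[e^{-\eta};\ |\zeta|<1\pm\eps,\ \eta>s-|\zeta|^2/2\mp\eps\big].
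\]
By Step 3 they are equivalent to
\[
\frac1{\theta\sqrt{2\pi K}}\int_{|z|<1\pm\eps}e^{-s+|z|^2/2\pm\eps}\,\gamma_d(dz)=\frac{|B_{1\pm\eps}|\,e^{-s\pm\eps}}{(2\pi)^{(d+1)/2}\,\theta\sqrt K}.
\]
Letting $\eps\to0$ and using \eqref{tilt}, we arrive at
\begin{equation}\label{torus}
\ell^{-d}\,\EE\,n(\TT,E_s)\sim\frac{\sqrt{\det J}}{(2\pi)^{(d+1)/2}\,\theta\sqrt{u_*E}}\;e^{-\Df-s}.
\end{equation}

\smallskip
\textit{Step 5: proving that $\Df=I(E)+o(1)$.}
For any density $m$ on $\TT$,
\begin{equation}\label{ent}
\Hf(m|\rho)=\Df+\tilde\theta\Big(\int wm-E-T\Big)+\Hf(m|\tilde m).
\end{equation}
Let $m$ be admissible in \eqref{I}, with finite entropy. By \eqref{ims} with $k=\lceil E\rceil^2$, there is a cube $Q_j^+$ with $\lambda_1(Q_j^+,V_m)\ge E-1/E$. Restrict $m$ to the concentric cube of side $\ell$, and identify that cube with $\TT$. This does not increase the entropy, and $\lambda_1(\TT,V_m)\ge E-1/E$. Shift $m$ so that $S_{V_m}$ is maximal at $0$; note that $S_{V_m}(0)=\int wm$.

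Put $r=\|V_m-V_{\tilde m}\|_{C^2}$ and $H=\Hf(m|\tilde m)$. By \eqref{hell} and the Cauchy inequality,
\[
r\le C\sup_x\int_{B(x,R)}|m-\tilde m|\le C(\sqrt{EH}+H).
\]
Hence $H\ge c\,\Xi(r)$. By \eqref{lin}, the middle term on the right of \eqref{ent} is at least $-\tilde\theta/E-E^{-1/25}(1+\Xi(r))$. Therefore $I(E)\ge\Df-o(1)$.

Conversely, let $m=\tilde m\exp(E^{-3/2}w)$. Then $\int wm-E-T$ lies between $cE^{-1/2}$ and $CE^{-1/2}$, and $\Hf(m|\tilde m)=O(E^{-2})$. So $\Hf(m|\rho)=\Df+o(1)$ and $\lambda_1(\TT,V_m)\ge E+1/E$. By \eqref{ims}, some cube $Q_j^+\subset\TT$ has $\lambda_1(Q_j^+,V_m)\ge E$. Cut $\TT$ open to a cube concentric with $Q_j^+$, and extend $m$ by $\rho$ to $\R^d$. This shows that $I(E)\le\Df+o(1)$.

\smallskip
\textit{Step 6: returning to $\R^d$.}
This is a simple form of the periodic approximation used in \cite{KP99}. Let $Q$ be a cube with side between $\ell-12E$ and $\ell-8E$. The restriction of $V$ to $Q$ has the same law in $\R^d$ and in $\TT$. For any $E'$,
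\begin{equation}\label{chain}
\begin{aligned}
(1-o(1))\,N(E'+1/E)&\le\ell^{-d}\,\EE\,n(Q,E')\le\ell^{-d}\,\EE\,n(\TT,E')\\
&\le(1+o(1))\,N(E'-1/E).
\end{aligned}
\end{equation}
The first inequality follows from \eqref{ims} in a large cube, with the $Q_j^+$ congruent to $Q$. The second is domain monotonicity. The third follows from \eqref{ims} on $\TT$ with $k=\lceil E\rceil^2$, and from \eqref{super}. Since $1/E=o(1/\theta)$ and all terms are monotone in $E'$, formula \eqref{main} follows from \eqref{torus}, Step 5 and \eqref{chain}. \qed

\medskip
The proof also describes the typical well. Fix $\kappa\in(0,1/4)$ and put
\[
b=E^{-\kappa},\qquad\Theta=\theta^{-2}E^{1-2\kappa}.
\]

\begin{cor}\label{c1}
Let $Q$ be as in Step 6 and let $s\in\R$. Let $\mathcal R$ be the event that $n(Q,E_s)\le1$ and the set $\{x\in Q:V(x)>E-\Theta\}$ has diameter at most $b$. Then
\[
\EE\,n(Q,E_s)\sim e^{-s}\ell^dN(E),\qquad\EE\big[n(Q,E_s);\ \mathcal R^c\big]=o(\ell^dN(E)).
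\]
\end{cor}

\begin{proof}
The first relation follows from \eqref{chain} and \eqref{main}. It is enough to prove the second one with $\TT$ in place of $Q$. Apply \eqref{tilt} to $\Phi=n1_{\mathcal R^c}$. If $F\le r_0$, then $|V-V_0|\le\theta^CE^{1/2}$, and by Lemma \ref{l1} we have $V\le E-\Theta$ outside $B_{b/2}$. So the claim follows from \eqref{tail} and \eqref{two}.
\end{proof}

\section{Extreme eigenvalues: finite volume setting}\label{s3}

In this section $L\to\infty$ and
\[
E=E(L)=\inf\{E':N(E')\le L^{-d}\},\qquad\theta=\theta(E(L)).
\]
By Theorem \ref{t1} and the relation $I(E)\sim\theta E$,
\begin{equation}\label{scales}
L^dN(E)\to1,\qquad E\sim\frac{u_*d\ln L}{\ln\ln L},\qquad\theta\sim\frac{\ln\ln L}{u_*}.
\end{equation}

\begin{theorem}\label{t2}
Assume \eqref{ass}. Let $D$ be a non-empty bounded open set with $|\partial D|=0$, and let $\psi_1,\psi_2,\dots$ be the normalized eigenfunctions of $\Delta+V$ in $LD$. There are random points $x_1,x_2,\dots$ such that, for every $k$, the vector
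\[
\Big(x_i/L,\ \theta\,(\lambda_i(LD)-E)\Big)_{i\le k}
\]
converges in law to the $k$ highest points of the Poisson process on $D\times\R$ with intensity $dz\,e^{-s}ds$. In particular,
\[
\PP\big(\theta\,(\lambda_1(LD)-E)\le s\big)\to\exp(-|D|e^{-s}).
\]
For every $i$ and $\kappa<1/4$, the integral of $\psi_i^2$ over $B(x_i,(\ln L)^{-\kappa})$ tends to $1$ in probability.
\end{theorem}

We pass from local to global eigenvalues by a splitting into boxes, as in \cite{BK16}. Tile $\R^d$ by cubes $Q_j$ of side $\ell-10E$. Let $Q_j^-$ and $Q_j^+$ be the concentric cubes of sides $\ell-12E$ and $\ell-8E$. Let $z_j$ be a maximum point of $V$ in $\overline{Q_j}$, and put
\[
s_j=\theta\,(\lambda_1(Q_j)-E),\qquad C_j=\overline{B(z_j,b)} .
\]
Given $M$, call the index $j$ \emph{deep} if $|z_j|\le2ML$ and $s_j>-M$.

\begin{prop}\label{p1}
{\rm(a)} The point process $\{(z_j/L,s_j)\}$ on $\R^d\times(-\infty,+\infty]$ converges in law to the Poisson process with intensity $dz\,e^{-s}ds$.

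{\rm(b)} Fix $M,\eps>0$. With probability tending to $1$ the following holds. For every deep $j$ one has $B(z_j,1)\subset Q_j$, $\lambda_2(Q_j^+)\le E_{-M}$, and $V\le E-\Theta$ on $Q_j^+\setminus C_j$. For every open $G\subset B_{ML}$ and every $s\in[-M,M]$,
\begin{equation}\label{count}
n(G,E_s)\le\#\{\text{deep }j:\ C_j\cap G\ne\varnothing,\ s_j>s-\eps\}.
\end{equation}
\end{prop}

\begin{proof}
There are $O((L/\ell)^d)$ cubes $Q_j$ meeting $B_{3ML}$. For fixed $s$, the non-negative integer
\[
n(Q_j^+,E_s-1/E)-n(Q_j^-,E_s)
\]
has mean $o((\ell/L)^d)$, by Corollary \ref{c1} and monotonicity in $s$. So with probability tending to $1$ it vanishes for all these cubes. The variables $\lambda_1(Q_j^-)$ are independent, and each exceeds $E_s$ with probability $\sim e^{-s}|Q_j|L^{-d}$. This proves (a).

Apply the same observation to the finitely many values $s'=-M,-M+\eps,\dots$ in $[-M,M]$. By Corollary \ref{c1}, we may also assume that the event $\mathcal R$, with $s=-M-1$, holds in $Q_j^+$ for all deep $j$. For such $j$ the set $\{x\in Q_j^+:V(x)>E-\Theta\}$ contains $z_j$ and meets $Q_j^-$. This gives the three properties of deep indices.

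To prove \eqref{count}, use \eqref{ims} at the level $E_{s'}$, where $s'$ is the largest grid value not exceeding $s$. Each term is at most $1$, and it vanishes unless $s_j>s'$. It also vanishes if $C_j$ misses $G$, since then $V\le E-\Theta$ on $G\cap Q_j^+$.
\end{proof}

The decay of eigenfunctions follows by Agmon's method \cite{Ag82}.

\begin{lem}\label{l4}
On the event of Proposition \ref{p1}(b), let $\psi$ be a normalized eigenfunction in an open set $G\subset B_{ML}$, with eigenvalue $\lambda\ge E-1$. Let $\mathcal J$ be a set of at most $k$ deep indices such that
\[
\lambda_1\Big(G\setminus\bigcup_{j\in\mathcal J}C_j\Big)\le\lambda-\eps/\theta ,
\]
and put $r(x)=\min_{j\in\mathcal J}|x-z_j|$. Then for every $p$
\[
\int_{2b\le r\le3b}(\psi^2+|\nabla\psi|^2)+\int_{r\ge3b}(\psi^2+|\psi|)=O(E^{-p}).
\]
\end{lem}

\begin{proof}
For Lipschitz $f$ the eigenvalue equation gives
\begin{equation}\label{agmon}
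\int\big(|\nabla(f\psi)|^2+(\lambda-V)f^2\psi^2\big)=\int|\nabla f|^2\psi^2 .
\end{equation}
On $\{b<r<4b\}$ we have $\lambda-V\ge\Theta/2$. Take a fixed number of nested shells between this set and $\{2b\le r\le3b\}$, and apply \eqref{agmon} to the corresponding cutoffs. Each application gains a factor $C/(\Theta b^2)=C\theta^2E^{4\kappa-1}$. This bounds the first integral.

Next take $f=\chi e^{r/\theta}$, where $\chi=0$ for $r\le2b$, $\chi=1$ for $r\ge3b$, and $|\nabla\chi|\le1/b$. By \eqref{agmon} and the assumption,
\[
\frac\eps\theta\int f^2\psi^2\le\frac2{\theta^2}\int f^2\psi^2+\frac C{b^2}\int_{2b\le r\le3b}\psi^2 .
\]
So $\int f^2\psi^2=O(E^{-p})$ for every $p$. Since $\int e^{-2r/\theta}\le Ck\theta^d$, the Cauchy inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Number the indices with $z_j\in LD$ so that $s_1\ge s_2\ge\dots$, and put $x_i=z_i$. Take $M$ large, with $D\subset B_M$, and then $\eps$ small. By Proposition \ref{p1}(a), with probability close to $1$ the numbers $s_1,\dots,s_{k+1}$ lie in $(-M+1,M-1)$ and differ by more than $3\eps$, and no deep $Q_j^+$ meets $L\partial D$. Domain monotonicity and \eqref{count} then give
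\[
s_i\le\theta\,(\lambda_i(LD)-E)\le s_i+\eps,\qquad i\le k .
\]
This proves the convergence in law.

By \eqref{count}, Lemma \ref{l4} applies to $\psi_i$ with $\mathcal J=\{1,\dots,i\}$. For $j<i$, let $\chi$ be a smooth cutoff equal to $1$ on $B(z_j,2b)$ and supported in $B(z_j,3b)$. By the lemma,
\[
\|(\Delta+V-\lambda_i(LD))(\chi\psi_i)\|_2=O(E^{-p})\quad\text{for every }p .
\]
The number $\lambda_i(LD)$ is at distance at least $\eps/\theta$ from the spectrum in $Q_j^+$. Hence $\|\chi\psi_i\|_2\to0$, and $\psi_i^2$ concentrates in $B(z_i,3b)$. Finally, $E=(\ln L)^{1-o(1)}$ and $\kappa<1/4$ was arbitrary.
\end{proof}

\section{One-island localization: time-dependent setting}\label{s4}

Let $X$ be the Brownian motion with generator $\Delta$ started at $0$, and let $\mathbf E$ denote expectation with respect to it. By the \emph{weight} of a set of paths $A$ we mean $\mathbf E[\exp\int_0^tV(X_s)\,ds;\,A]$. The solution $v(t,\cdot)$ of \eqref{pam} is the density of $X_t$ under this weight. Put
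\[
L=t\,\Big(\frac{u_*}{d\,\ln t\,\ln\ln t}\Big)^{1/2},\qquad E=E(L),\qquad\beta=t/\theta ,
\]
and keep the notation of Section \ref{s3}. By \eqref{scales}, $\beta\sim L\sqrt E$. Following the scheme of \cite{KLMS09} and \cite{BKS18}, we penalize local eigenvalues by the distance: let $Z_t$ be a point $z_j$ for which
\[
\Psi_j=s_j-|z_j|/L
\]
is maximal.

\begin{theorem}\label{t3}
Assume \eqref{ass}. Then for every $\kappa<1/4$
\[
\frac1{U(t)}\int_{B(Z_t,(\ln t)^{-\kappa})}v(t,x)\,dx\to1\quad\text{in probability},\qquad t\to\infty .
\]
Moreover, the pair $\big(\theta\,(t^{-1}\ln U(t)-E),\ Z_t/L\big)$ converges in law to a pair $(\Psi,Z)$ of independent variables. Here $Z$ has density $c_d^{-1}e^{-|z|}$ and $\PP(\Psi\le s)=\exp(-c_de^{-s})$, with $c_d=\int_{\R^d}e^{-|z|}dz$.
\end{theorem}

We first show that travelling a distance $r$ costs $r\sqrt E$ in the exponent.

\begin{lem}\label{l5}
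Fix $M,\eps>0$ and $\delta\in(0,1/16)$. With probability tending to $1$, one has $|V(x)|\le\ln(t+|x|)$ for all $x$, and the following estimates hold, with non-random $o(\beta)$.

{\rm(i)} For every open $G\subset B_{2t^2}$, $r\ge0$ and $\tau\in[1,t]$,
\begin{multline*}
\mathbf E\Big[e^{\int_0^\tau V(X_s)ds};\ X[0,\tau]\subset G,\ \max_{[0,\tau]}|X|\ge r\Big]\\
\le1+\exp\Big(\tau\max(\lambda_1(G),E-1)-(1-2\delta)\sqrt E\,r+o(\beta)\Big).
\end{multline*}

{\rm(ii)} For every $j$ with $|s_j|\le M$ and $\eps L\le|z_j|\le ML$,
\[
\ln U(t)\ge t\lambda_1(Q_j)-(1+\delta)\sqrt E\,|z_j|-o(\beta).
\]
\end{lem}

\begin{proof}
The bound on $|V|$ follows from a union bound, since Poisson variables have all exponential moments. Call a unit lattice cube \emph{bad} if $|V|>\delta E$ somewhere in it. This requires at least $c\delta E$ points nearby. As $E\ln E\sim u_*d\ln t$, it has probability at most $t^{-\gamma}$ for some $\gamma=\gamma(\delta)\in(0,1)$. Put $h=t^{\gamma/(4d)}$. Badness has a finite range of dependence. So there is a constant $n_0$ such that, with probability tending to $1$, every ball of radius $2h$ centred in $B_{3t^2}$ meets at most $n_0$ bad cubes. We work on these events.

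(i) We use Davies' exponential weights \cite{Da89}. Let $O$ be the union of the bad cubes, and let $O'$ be its open $2E$-neighbourhood. Put
\[
f(x)=(1-\delta)\sqrt E\;\inf_\pi\operatorname{length}(\pi\setminus O'),
\]
where $\pi$ runs over polygonal paths from $0$ to $x$. Then $|\nabla f|\le(1-\delta)\sqrt E$, and $\nabla f=0$ in $O'$. Outside $O$ we have
\[
V+|\nabla f|^2\le(\delta+(1-\delta)^2)E\le E-1 .
\]
Let $\Lambda=\max(\lambda_1(G),E-1)$. The IMS formula, with one cutoff supported in $O'$ and one vanishing on $O$, gives $\lambda_1(G,V+|\nabla f|^2)\le\Lambda+1/E$.

A path from $0$ to $x\in B_{2t^2}$ contains $\lfloor|x|/h\rfloor$ consecutive pieces, each joining the centre of a ball of radius $h$ to its boundary, with centres in $B_{2t^2}$. Each piece has length at least $h-5n_0E$ outside $O'$. Therefore
\[
f(x)\ge(1-2\delta)\sqrt E\,|x|-h\sqrt E .
\]

Let $k_s$ be the Dirichlet heat kernel of $\Delta+V$ in $G$, started at $0$. Integration by parts gives
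\[
\tfrac12\partial_s\|e^fk_s\|_2^2\le\lambda_1(G,V+|\nabla f|^2)\,\|e^fk_s\|_2^2 ,
\]
and $\|e^fk_1\|_2\le t^C$ by comparison with the Gaussian kernel. Hence $\|e^fk_s\|_2\le t^Ce^{s(\Lambda+1/E)}$ for $s\ge1$.

The paths that oscillate by more than $t^{2/3}$ on some time interval of length $1$ contribute at most $\exp(Ct\ln t-ct^{4/3})\le1$. For the other paths, $|X_i|\ge r-t^{2/3}$ at some integer time $i\in[1,\tau]$. By the Markov property, they contribute at most
\[
\sum_i\big\|k_i1_{|x|\ge r-t^{2/3}}\big\|_2\;e^{(\tau-i)\Lambda}|G|^{1/2}.
\]
This proves (i), since $t/E+t^{2/3}\sqrt E=o(\beta)$.

(ii) Let $\tau=|z_j|/(2\sqrt E)$ and $y\in Q_j$. Let $Y$ be the Brownian bridge from $0$ to $y$ in time $\tau$. By Jensen's inequality,
\[
v(\tau,y)\ge(4\pi\tau)^{-d/2}\exp\Big(-\frac{|y|^2}{4\tau}-\int_0^\tau\mathbf E|V(Y_s)|\,ds\Big).
\]
If $\min(s,\tau-s)\ge\sqrt t$, the coordinates of $Y_s$ have variance at least $h^2$. Then $Y_s\in O$ with probability $O(h^{-d})$, and $\mathbf E|V(Y_s)|\le\delta E+1$. For the other $s$ this mean is $O(\ln t)$. Thus
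\[
\ln v(\tau,y)\ge-\tfrac12(1+\delta)\sqrt E\,|z_j|-o(\beta).
\]
Let $\psi\ge0$ be the normalized ground state in $Q_j$. Then
\[
U(t)\ge\inf_{Q_j}v(\tau,\cdot)\;e^{(t-\tau)\lambda_1(Q_j)}\|\psi\|_1^2 ,
\]
and $\tau\lambda_1(Q_j)=\frac12\sqrt E\,|z_j|+o(\beta)$. Finally, $\|\nabla\psi\|_2^2\le C\ln t$, so Nash's inequality gives
\begin{equation}\label{nash}
\|\psi\|_1\ge c(\ln t)^{-d/4}.
\end{equation}
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
\textit{Step 1: choosing the environment.}
Since $\theta(\cdot)$ increases, \eqref{main} gives $N(E'+1/\theta)\le e^{-1/2}N(E')$ for all $E'\ge E$. So $N(E_s)\le Ce^{-s/2}L^{-d}$ for all $s\ge0$. By \eqref{super}, the event
\begin{equation}\label{far}
\lambda_1(B_{(k+1)L})\le E_{k/4}\quad\text{for all integers }k\ge M
\end{equation}
fails with probability at most $C\sum_{k\ge M}k^de^{-k/8}$. On this event, $\Psi_j\le-M/2$ for all $j$ that are not deep. Together with Proposition \ref{p1}(a), this shows that $(\max_j\Psi_j,Z_t/L)$ converges in law to the highest point of the Poisson process with intensity $e^{-s}ds\,e^{-|z|}dz$. That point has the law of $(\Psi,Z)$.

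Mark the maximizing index by $*$, and put $r_*=|z_*|/L$. Take a large integer $M$, then a small $\eps$, and let $\delta=\eps/(4M)$. With probability as close to $1$ as we wish, \eqref{far} and the conclusions of Proposition \ref{p1}(b) and Lemma \ref{l5} hold, all deep $j$ have $s_j<M-1$, and
\[
\Psi_*>-M/4,\qquad\eps\le r_*\le M/2,\qquad\Psi_j\le\Psi_*-10\eps\quad(j\ne*).
\]
We work on this event. By Lemma \ref{l5}(ii),
\begin{equation}\label{low}
\ln U(t)\ge tE+\beta(\Psi_*-\eps).
\end{equation}
For $r\le M$ put $s(r)=\Psi_*+r-8\eps$. A deep index $j\ne*$ for which $C_j$ meets $B_{rL}$ has $s_j\le s(r)-\eps$. Hence \eqref{count}, with levels above $M$ replaced by $M$, gives
\begin{equation}\label{eig}
\begin{gathered}
\lambda_2(B_{rL})\le E_{s(r)},\qquad\lambda_1(B_{rL}\setminus C_*)\le E_{s(r)},\\
\lambda_1(B_{rL})\le E_{\max(s(r),\,s_*+\eps)} .
\end{gathered}
\end{equation}

\textit{Step 2: discarding paths.}
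Let $G=B_{(r_*+4\eps)L}$ and $t'=t-\sqrt t$. We show that three families of paths have weight negligible in comparison with \eqref{low}.

(a) Paths that leave $B_{ML}$. Those leaving $B_{t^2}$ have weight at most
\[
C\sum_{k\ge t^2-1}(t+k+1)^te^{-ck^2/t}\le1 .
\]
For the others, let $\max|X|\in[kL,(k+1)L)$ with $k\ge M$. By Lemma \ref{l5}(i) and \eqref{far}, such paths have weight at most $1+e^{tE-\beta k/2}$. There are at most $t^2$ values of $k$.

(b) Paths that stay in $B_{ML}$ and leave $G$. Divide $[r_*+4\eps,M)$ into finitely many intervals $[r,r')$ of length at most $\eps$. By Lemma \ref{l5}(i) and \eqref{eig}, the paths with $\max|X|/L\in[r,r')$ have weight at most $e^{tE+\beta a}$, where
\[
a=\max\big(s(r'),\,s_*+\eps\big)-r+\eps\le\Psi_*-2\eps .
\]

(c) Paths that stay in $G$ and avoid $C_*$ up to time $t'$. Split them in the same way according to $\max_{[0,t']}|X|$, and apply Lemma \ref{l5}(i) in $B_{r'L}\setminus C_*$ with $\tau=t'$. The remaining time changes the exponent by $O(\sqrt t\ln t)=o(\beta)$. We get the same bound with $a=s(r')-r+\eps\le\Psi_*-6\eps$.

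The remaining paths stay in $G$ and hit $C_*$ by time $t'$. By Lemma \ref{l5}(i) with $r=|z_*|-b$, their weight is at most $e^{tE+\beta(\Psi_*+2\eps)}$. Together with \eqref{low}, this gives
\[
\big|\theta\,(t^{-1}\ln U(t)-E)-\Psi_*\big|\le3\eps ,
\]
and the limit law follows.

\textit{Step 3: the endpoint of the remaining paths.}
Let $k_\tau(y,x)$ be the Dirichlet heat kernel of $\Delta+V$ in $G$. By the strong Markov property at the hitting time of $C_*$, the contribution of these paths to $v(t,\cdot)$ is a mixture of the functions $k_\tau(y,\cdot)$ with $y\in C_*$ and $\tau\ge\sqrt t$.

We have $\lambda_1(G)\ge E_{s_*}$. By \eqref{eig}, both $\lambda_2(G)$ and $\lambda_1(G\setminus C_*)$ are at most $\lambda_1(G)-4\eps/\theta$. Let $\psi\ge0$ be the normalized ground state in $G$. It satisfies \eqref{nash}, for the same reason as before. By Lemma \ref{l4}, only a fraction $o(1)$ of its integral lies outside $B(z_*,3b)$. The spectral theorem gives
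\[
\big\|e^{-(\tau-1)\lambda_1(G)}k_\tau(y,\cdot)-\langle k_1(y,\cdot),\psi\rangle\,\psi\big\|_1\le t^Ce^{-4\eps(\tau-1)/\theta}.
\]
Since $|V|\le C\ln t$ in $G$, we have $k_1(y,x)\ge t^{-C}$ for $x,y\in B(z_*,3b)$, and hence $\langle k_1(y,\cdot),\psi\rangle\ge t^{-C}$. The error above is therefore negligible, uniformly in $y\in C_*$ and $\tau\ge\sqrt t$. So each $k_\tau(y,\cdot)$ has a fraction $1-o(1)$ of its integral in $B(z_*,3b)$, and the same holds for $v(t,\cdot)$. As $E=(\ln t)^{1-o(1)}$ and $\kappa<1/4$ was arbitrary, the proof is complete.
\end{proof}

\section{Explicit expressions as $E\to+\infty$}\label{s5}

By Step 5 of the proof of Theorem \ref{t1}, one need not solve the variational problem \eqref{I}. Up to $o(1)$, its value is the number $\Df$, which is computed from one ground state and two scalar equations. A less precise formula involves only integrals of $u$.

\begin{prop}\label{p2}
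Under \eqref{ass},
\[
I(E)=\theta E-\rho\int(e^{\theta u}-1)\,dy+\tr\sqrt{\theta J/2}+O(\theta E^{2/5}).
\]
\end{prop}

\begin{proof}
The number $\Df$ is the maximum over $\theta'$ of $\theta'(E+T)-\rho\int(e^{\theta'w}-1)$. Replacing the maximizer $\tilde\theta$ by $\theta$ changes the value by $O(E|\tilde\theta-\theta|^2)=O(\theta^C)$. By Taylor's formula,
\[
\rho\int(e^{\theta w}-e^{\theta u})=\theta\int(w-u)m_0+O(\theta^C)=\theta(\mu+T-E)+O(\theta^C).
\]
Hence $\Df=\theta E-\rho\int(e^{\theta u}-1)+\theta(E-\mu)+O(\theta^C)$. It remains to use Lemma \ref{l2}(i).
\end{proof}

The first two terms form the Cram\'er transform of $V(0)$, and the third is the cost of the zero-point energy. By Lemma \ref{l1}, the prefactor in \eqref{main} is always $E^{(d-1)/2}$ up to powers of $\ln E$. These powers depend on the shape of the maximum of $u$.

\begin{exa}
Let $u$ attain its maximum at a single point, with a non-singular Hessian $-\Sigma$. Then $J=-\theta\int m_0\nabla^2u\sim\theta E\,\Sigma/u_*$, and
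\[
N(E)\sim\frac{\sqrt{\det\Sigma}}{(2\pi u_*)^{(d+1)/2}}\Big(\frac{\ln E}{u_*}\Big)^{d/2-1}E^{(d-1)/2}\,e^{-I(E)} .
\]
\end{exa}

\begin{exa}
Let the maximum be attained only at $0$, and let $u(y)=u_*-|y|^p$ near $0$, with $p>3$. The substitution $y\mapsto\theta^{-1/p}y$ shows that $J$ is equivalent to a constant times $\theta^{2/p}E$ times the identity matrix. Hence, with a positive constant $C$,
\[
N(E)\sim C\,(\ln E)^{d/p-1}E^{(d-1)/2}\,e^{-I(E)} .
\]
\end{exa}

\end{document}
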